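\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=30mm,vmargin=25mm]{geometry}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inv}{^{-1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Hp}{\overline{H}{}^1_p}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Amenable groups, $L^p$-cohomology and hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

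\begin{abstract}
Caprace, Cornulier, Monod and Tessera identified the amenable non-elementary hyperbolic locally compact groups with the mapping tori of compacting automorphisms. We reach their conclusion from much weaker hypotheses: it suffices that the group have a noncompact closed amenable normal subgroup and nonzero first reduced $L^p$-cohomology for some $1<p<\infty$. The case of discrete groups proves Gromov's vanishing conjecture for the reduced $\ell^p$-cohomology of amenable groups in degree one. The main tool is a Poincar\'e inequality which holds, with a universal constant, on every unimodular amenable group. In the opposite direction, we construct a finitely generated amenable group which has a Morse element and is not hyperbolic.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{From Heintze groups to $L^p$-cohomology}

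E.~Heintze~\cite{Hei} showed that a connected Lie group with a negatively curved left-invariant metric is the semidirect product of a nilpotent group and a one-parameter group which contracts it. Caprace, Cornulier, Monod and Tessera~\cite{CCMT} found the large-scale form of this theorem. Call an automorphism $\alpha$ of a locally compact group $H$ \textbf{compacting} if there is a compact subset of $H$ which, for each $h\in H$, contains $\alpha^n(h)$ for all large $n$. Their main result identifies the amenable non-elementary hyperbolic locally compact groups with the mapping tori of compacting automorphisms of noncompact groups.

Among Lie groups, hyperbolicity is detected by an analytic invariant: the \textbf{first reduced $L^p$-cohomology} $\Hp(G)$. This is the space of functions on $G$ with gradient in $L^p$, modulo those which can be approximated by constants and $L^p$ functions (see Section~\ref{sec:pre}). By work of Pansu~\cite{Pan}, Tessera~\cite{Tes} and Cornulier--Tessera~\cite{CT}, a connected Lie group, or a linear algebraic group over a non-Archimedean local field of characteristic zero, is non-elementary hyperbolic if and only if $\Hp(G)\neq 0$ for some $p>1$. The proofs rely on the structure theory of these groups. For general groups, non-vanishing is far weaker than hyperbolicity: it holds for all finitely generated groups with infinitely many ends, and for all non-amenable discrete subgroups of rank one simple Lie groups.

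We show that this weak property suffices for the theorem of~\cite{CCMT}, and that only a normal subgroup needs to be amenable. Throughout the paper, locally compact groups are assumed to be $\sigma$-compact; hyperbolic ones always are.

\begin{thmintro}\label{thm:A}
For a locally compact group $G$, the following are equivalent.
\begin{enumerate}[(i)]
\item $G$ has a noncompact closed amenable normal subgroup, and $\Hp(G)\neq0$ for some $p\in(1,\infty)$.
\item $G$ is amenable and non-elementary hyperbolic.
\item $G=H\rtimes_\alpha\ZZ$ or $G=H\rtimes_\alpha\RR$, where $H$ is noncompact and $\alpha(1)$ is compacting.
\end{enumerate}
\end{thmintro}

The equivalence of (ii) and (iii) is \cite[Theorem~A]{CCMT}, and (iii) implies (i) by~\cite{CT}. What is new is that (i) implies the other two conditions. For the groups in (iii), the exact range of $p$ for which $\Hp(G)\neq0$ was computed in \cite[Theorem~7]{CT}. Thus the vanishing of $\Hp(G)$ is now decided for every $p\in(1,\infty)$ and every group with noncompact amenable radical. The normal subgroup cannot be omitted from (i), as $\ZZ^2*\ZZ$ shows, and $p=1$ cannot be allowed, as $\ZZ$ shows.

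\medskip
Here is an outline of the proof. We choose a F\o lner set of almost minimal volume among those whose boundary is bounded by a suitable concave function of the volume. Minimality forces this set to satisfy an \emph{internal} isoperimetric inequality, of dimension as large as we like. The result is a Poincar\'e inequality on unimodular amenable groups whose constant depends only on $p$ (Theorem~\ref{thm:poincare}). If $G$ is unimodular, we apply it at larger and larger scales in the normal subgroup and find that the cohomology vanishes. If $G$ is not unimodular, each class is represented by a cocycle $b$ whose norm is contracted under conjugation by some element $\xi$. The Poincar\'e inequality then shows that $b$ is either zero or proper on the kernel of the modular function. In the latter case $\xi$ is compacting on that kernel.

\subsection{Gromov's vanishing conjecture}

Cheeger and Gromov~\cite{CG} proved that the $\ell^2$-Betti numbers of a group with an infinite amenable normal subgroup vanish. Gromov~\cite[\S8.A]{Gro} conjectured that the reduced $\ell^p$-cohomology of a finitely generated amenable group vanishes for all $1<p<\infty$. In degree one, Tessera~\cite{Tes} proved this for groups with a controlled F\o lner sequence, such as polycyclic groups. Gournay~\cite{Go2} proved it for all amenable groups when $p\le2$, and for Liouville groups when $p$ is arbitrary. Further results under hypotheses on F\o lner sets or on isoperimetry are in \cite{Go1,Go3,Tho}, and results under commutation hypotheses on a normal subgroup are in~\cite{BMV}. The unimodular half of Theorem~\ref{thm:A} needs no such hypothesis.

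\begin{thmintro}\label{thm:B}
Let $G$ be a unimodular locally compact group with a noncompact closed amenable normal subgroup. Then $\Hp(G)=0$ for all $p\in(1,\infty)$.

In particular, $\overline H{}^1(\Gamma,\ell^p(\Gamma))=0$ for all $p\in(1,\infty)$ if $\Gamma$ is a countable group which is amenable or has an infinite amenable normal subgroup.
\end{thmintro}

Our argument uses level sets of functions, and it leaves Gromov's conjecture open in degrees two and higher.

\subsection{Cocompact amenable subgroups}

Since $\Hp$ is a quasi-isometry invariant, the hypothesis of hyperbolicity can be weakened in \cite[Theorem~D]{CCMT} as well. That theorem involves the \textbf{standard rank one groups}, which are certain closed groups of isometries of rank one symmetric spaces or of locally finite trees, acting $2$-transitively on the boundary.

\begin{corintro}\label{cor:C}
Let $G$ be a compactly generated locally compact group with a closed cocompact amenable subgroup. Then $\Hp(G)\neq0$ for some $p\in(1,\infty)$ if and only if $G$ is non-elementary hyperbolic. In that case, either $G$ is as in Theorem~\ref{thm:A}, or its quotient by a compact normal subgroup is a standard rank one group.
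\end{corintro}

For graphs, one obtains an analytic counterpart of \cite[Corollary~C]{CCMT}.

\begin{corintro}\label{cor:D}
Let $X$ be a connected locally finite graph with a closed amenable vertex-transitive group of automorphisms. Then $X$ carries a non-constant $p$-harmonic function of finite $p$-energy, for some $p\in(1,\infty)$, if and only if $X$ is quasi-isometric to the $3$-regular tree.
\end{corintro}

\subsection{Does a Morse geodesic suffice?}

Hyperbolicity also has well-known geometric weakenings, such as the existence of a Morse geodesic or of a cut point in an asymptotic cone. Le Boudec~\cite{LB} proved that a compactly generated group which satisfies a law and has such a cut point is hyperbolic. On the other hand, Olshanskii, Osin and Sapir~\cite{OOS} constructed non-hyperbolic amenable groups with one asymptotic cone a tree. A variation on their construction shows that even a periodic Morse geodesic cannot replace the cohomological hypothesis in Theorem~\ref{thm:A}.

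\begin{thmintro}\label{thm:E}
Let $\omega\colon\NN\to[2,\infty)$ be non-decreasing and unbounded. There is an (infinite locally finite)-by-$\ZZ$ group $\Gamma=\la a,t\ra$ in which $L=\la t\ra$ is a geodesic line with the following property. If $x,y\in\Gamma$ satisfy $d(x,y)\le d(x,L)$, and $x',y'$ are points of $L$ closest to $x,y$ respectively, then $d(x',y')\le\omega(d(x,L))$.
\end{thmintro}

When $\omega$ is sublinear, this contraction property implies that $L$ is Morse~\cite{ACGH}, so that \emph{all} asymptotic cones of $\Gamma$ have cut points~\cite{DMS}. Yet $\Gamma$ is amenable and not virtually cyclic, hence not hyperbolic.

\subsection*{Organization of the paper}

Section~\ref{sec:pre} fixes the notation and collects three elementary lemmas. The Poincar\'e inequality is proved in Section~\ref{sec:poincare}; amenability enters the proofs of the new implications only there. Section~\ref{sec:unimod} proves Theorem~\ref{thm:B}. Section~\ref{sec:nonunimod} treats non-unimodular groups and completes the proofs of Theorem~\ref{thm:A} and its corollaries. Section~\ref{sec:morse}, which is independent of the others, proves Theorem~\ref{thm:E}.

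\section{Preliminaries on Dirichlet functions}\label{sec:pre}

We follow the definitions of~\cite{CT}. Fix $p\in(1,\infty)$ and a locally compact group $G$ with a left Haar measure. We write $\|\cdot\|$ for the norm of $L^p(G)$ and $\rho$ for right translation: $(\rho(g)f)(x)=f(xg)$. The modular function $\Delta$ is given by
$$\|\rho(g)v\|=\Delta(g)^{-1/p}\|v\|.$$
Its restriction to a closed normal subgroup is the modular function of that subgroup.

A Borel function $f\colon G\to\RR$ is a \textbf{Dirichlet function} if $b_f(g)=\rho(g)f-f$ lies in $L^p(G)$ for all $g$ and depends continuously on $g$. We usually write $b$ for $b_f$. It satisfies the cocycle identity $b(gh)=b(g)+\rho(g)b(h)$, and it is zero if and only if $f$ is almost everywhere constant. The space $D^p(G)$ of Dirichlet functions carries the seminorms $\sup_{g\in Q}\|b_f(g)\|$, with $Q$ compact, and
$$\Hp(G)=D^p(G)\big/\,\overline{L^p(G)+\RR}.$$
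This is the first reduced cohomology of $G$ with coefficients in $(L^p(G),\rho)$. We call $f$ \textbf{negligible} if its class in $\Hp(G)$ is zero.

For a compactly supported probability measure $\nu$ on $G$, and for $f$ bounded or in $L^p(G)$, put $(\rho(\nu)f)(x)=\int f(xg)\,d\nu(g)$. Then $\rho(\nu*\nu')=\rho(\nu)\rho(\nu')$. If $f$ is a bounded Dirichlet function, then
$$\rho(\nu)f-f=\int b\,d\nu\in L^p(G),$$
so averaging does not change the class of $f$. We shall also use that a compact subset $K$ of $L^p(G)$ is \textbf{tight}: for each $\eta>0$ there is a compact $D\subseteq G$ with $\|\one_{G\setminus D}\,v\|\le\eta$ for all $v\in K$.

The first lemma is standard; compare~\cite{Go2}.

\begin{lem}\label{lem:trunc}
Bounded functions are dense in $D^p(G)$. A Dirichlet function which belongs to $C_0(G)$ is negligible.
\end{lem}

\begin{proof}
Let $f\in D^p(G)$ and $f_t=\max(-t,\min(f,t))$ for $t>0$. We have $|b_{f_t}(g)-b_{f_t}(h)|\le|b_f(g)-b_f(h)|$ pointwise, so the cocycles $b_{f_t}$ form an equicontinuous family. By dominated convergence, $b_{f_t}(g)$ tends to $b_f(g)$ as $t\to\infty$ and to $0$ as $t\to0$. By equicontinuity, both limits are uniform on compact sets. Finally, if $f\in C_0(G)$, then $f-f_t\in L^p(G)$ for every $t>0$.
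\end{proof}

In what follows, $M$ will be a unimodular group, usually a closed subgroup of $G$. We write $|A|$ for the Haar measure in $M$ of a subset $A$, and densities of measures on $M$ are taken with respect to that Haar measure.

\begin{lem}\label{lem:sub}
Let $M$ be a closed unimodular subgroup of $\Ker\Delta$. For a compact set $\Omega\subseteq G$ put $c(\Omega)=|M\cap\Omega\inv\Omega|$, so that $c(x\Omega)=c(\Omega)$ for all $x\in G$.
\begin{enumerate}[(a)]
\item For all $v\in L^p(G)$ we have $\int_\Omega\int_M|v(xm)|^p\,dm\,dx\le c(\Omega)\|v\|^p$.
\item Let $\nu$ be a compactly supported probability measure on $M$ with density at most $1/V$. Then $\|\one_\Omega\,\rho(\nu)v\|\le(c(\Omega)/V)^{1/p}\|v\|$.
\item As $V\to\infty$, we have $\|\rho(\nu)v\|\to0$, uniformly for $\nu$ as in (b) and for $v$ in a compact subset of $L^p(G)$. In particular, if $M$ is noncompact, then $L^p(G)$ has no nonzero $\rho(M)$-invariant vector.
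\end{enumerate}
\end{lem}

\begin{proof}
For $z\in G$, the set $\{m\in M:zm\in\Omega\}$ is contained in a left translate of $M\cap\Omega\inv\Omega$. Hence this set and its inverse have measure at most $c(\Omega)$. The substitution $z=xm$ now gives (a), and (b) follows by Jensen's inequality.

If $v$ is continuous and supported in $\Omega$, the same observation gives $\|\rho(\nu)v\|_\infty\le c(\Omega)\|v\|_\infty/V$, while $\|\rho(\nu)v\|_1\le\|v\|_1$. As $p>1$, it follows that $\|\rho(\nu)v\|\to0$. Such functions $v$ are dense and the operators $\rho(\nu)$ have norm at most one, whence~(c).
\end{proof}

The last lemma is a case of a theorem of Tessera~\cite{Tes}; we include a short proof.

\begin{lem}\label{lem:sublin}
Suppose that $G$ is unimodular and generated by a compact symmetric identity neighbourhood $S$. For every $f\in D^p(G)$ we have $\sup_{g\in S^r}\|b(g)\|=o(r)$.
\end{lem}

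\begin{proof}
Given $\eta>0$, choose a compact set $D$ with $\|\one_{G\setminus D}\,b(s)\|\le\eta$ for all $s\in S$, and choose $k$ with $D\inv D\subseteq S^{k-1}$. Let $g=s_1\cdots s_n$ be a geodesic word with $n\le r$, and let $g_i=s_1\cdots s_i$. Then $b(g)=\sum_{i<n}\rho(g_i)b(s_{i+1})$. The function $\rho(g_i)(\one_Db(s_{i+1}))$ is supported in $Dg_i\inv$, and $Dg_i\inv$ meets $Dg_j\inv$ only if $|i-j|<k$. So at most $k$ of these functions are nonzero at any point, and
$$\|b(g)\|\le k\,r^{1/p}\max_{s\in S}\|b(s)\|+\eta r.\qedhere$$
\end{proof}

\section{A Poincar\'e inequality for amenable groups}\label{sec:poincare}

The goal of this section is the following theorem. Put
$$\theta=1-\frac1{2p},\qquad \kappa=1-2^{-1/(2p)},\qquad C_p=\frac2{\kappa^2}.$$

\begin{thm}\label{thm:poincare}
Let $M$ be a unimodular amenable locally compact group, and let $\mu$ be a compactly supported probability measure on $M$ with density at most $1/V$. Let $\varphi\colon M\to\RR$ be a Borel function of finite \textbf{energy}
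$$E=\int_M\int_M|\varphi(ym)-\varphi(y)|^p\,dy\,d\mu(m).$$
Then for every $0<\eps\le1/2$ there is $c\in\RR$ such that
$$\mu\Big\{m:\ |\varphi(m)-c|>C_p\,\eps^{-2}(E/V)^{1/p}\Big\}\le4\eps.$$
\end{thm}

No invariance is required of $\mu$, and $M$ need not be compactly generated. The statement fails in a non-abelian free group: if $\mu$ is uniform on the ball of radius $r$ and $\varphi$ is the indicator function of a half-tree, then $E\le r$, while $V$ is exponential in $r$.

\medskip
Rescaling the Haar measure multiplies $E$ and $V$ by the same factor. For the proof we may therefore assume that $V=1/\eps$, so that the density $a$ of $\mu$ satisfies $a\le\eps$. Consider the symmetric left-invariant kernel
$$J(y,z)=\tfrac12\big(a(y\inv z)+a(z\inv y)\big).$$
By unimodularity, $\int J(y,z)\,dz=1$ for all $y$. Moreover
$$E=\iint|\varphi(y)-\varphi(z)|^pJ(y,z)\,dy\,dz.$$
For Borel sets, write $e(A,B)=\int_A\int_BJ$ and $\partial A=e(A,M\setminus A)$. If $F$ has finite measure, then
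\begin{equation}\label{eq:inner}
|F|-\partial F=e(F,F)=\int_F\mu(y\inv F)\,dy=\int|F\cap Fm\inv|\,d\mu(m).
\end{equation}

\subsection{F\o lner sets with an internal isoperimetric inequality}

Optimal F\o lner sets are known to be well connected at their own scale, see~\cite{GL}. We need an estimate at all smaller scales, and obtain it by adding a concave term to the quantity being optimized. The device is akin to the one by which Koml\'os and Szemer\'edi~\cite{KS} find expanders inside finite graphs.

\begin{lem}\label{lem:folner}
There is a Borel set $F\subseteq M$ of finite measure such that $\mu(F)\ge1-2\eps$ and
$$e(A,F\setminus A)\ge\kappa\eps|A|^\theta$$
for every Borel set $A\subseteq F$ with $1\le|A|\le|F|/2$.
\end{lem}

\begin{proof}
Let $\mathcal F$ be the family of Borel sets $F$ satisfying
$$1\le|F|<\infty\qquad\text{and}\qquad\partial F\le\eps\big(|F|+|F|^\theta\big).$$
This family is not empty. Indeed, by F\o lner's condition \cite[\S3.6]{Gre} and unimodularity, there is a compact set $F$ of positive measure with $|F\cap Fm\inv|\ge(1-\eps)|F|$ for all $m\in\supp\mu$. By \eqref{eq:inner} it satisfies $\partial F\le\eps|F|$. Moreover $(1-\eps)|F|\le e(F,F)\le\eps|F|^2$, so $|F|\ge1$.

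Choose $F\in\mathcal F$ with $|F|<1+\inf\{|F'|:F'\in\mathcal F\}$. Let $A\subseteq F$ and $B=F\setminus A$ have measures $s$ and $t$, with $1\le s\le t$. Both $s$ and $t$ are at most $|F|-1$, so neither $A$ nor $B$ belongs to $\mathcal F$. Consequently
$$2e(A,B)=\partial A+\partial B-\partial F\ge\eps\big(s^\theta+t^\theta-(s+t)^\theta\big)\ge\eps(2-2^\theta)s^\theta=2\kappa\eps s^\theta.$$
The second inequality holds because $(s+t)^\theta-t^\theta$ is a decreasing function of $t$.

Finally, $\partial F\le2\eps|F|$ since $|F|\ge1$. By \eqref{eq:inner}, some $y\in F$ satisfies $\mu(y\inv F)\ge1-2\eps$. As $J$ is left-invariant, the set $y\inv F$ has both required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:poincare}}

It remains to run the classical level set argument (see~\cite{Maz}) inside the set $F$ of Lemma~\ref{lem:folner}. Let $c$ be a median of $\varphi$ on $F$ with respect to Haar measure, and put
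$$A_t=\{y\in F:\varphi(y)>c+t\}\qquad(t\ge0).$$
The function $t\mapsto|A_t|$ is non-increasing and right-continuous, is at most $|F|/2$, and tends to $0$. For integers $j\ge0$ let
$$t_j=\min\{t\ge0:|A_t|\le2^j\}.$$
This sequence is non-increasing, and $t_j=0$ for large $j$. If $t_{j+1}\le t<t_j$, then $|A_t|>2^j\ge1$. Lemma~\ref{lem:folner}, Fubini's theorem and H\"older's inequality therefore give
\begin{align*}
(t_j-t_{j+1})\,\kappa\eps\,2^{j\theta}
&\le\int_{t_{j+1}}^{t_j}e(A_t,F\setminus A_t)\,dt\\
&\le\int_{A_{t_{j+1}}}\int_M|\varphi(y)-\varphi(z)|\,J(y,z)\,dz\,dy\\
&\le E^{1/p}\,|A_{t_{j+1}}|^{1-1/p}\ \le\ 2E^{1/p}\,2^{j(1-1/p)}.
\end{align*}
Thus $t_j-t_{j+1}\le2(\kappa\eps)\inv E^{1/p}\,2^{-j/(2p)}$. Summing over $j$ and recalling that $V=1/\eps$, we obtain
$$t_0\le C_p\,\eps\inv E^{1/p}\le C_p\,\eps^{-2}(E/V)^{1/p}=:T.$$
Hence $|A_T|\le1$, and so $\mu(A_T)\le\eps$. The same argument applies to $-\varphi$ and its median $-c$. Since $\mu(M\setminus F)\le2\eps$, we conclude that $\mu\{|\varphi-c|>T\}\le4\eps$.\qed

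\subsection{Dirichlet functions along an amenable subgroup}

We shall use Theorem~\ref{thm:poincare} through the following consequence. Write $[t]=\min(1,|t|)$; this is a subadditive function on $\RR$.

\begin{cor}\label{cor:key}
Let $M$ be a closed unimodular amenable subgroup of $G$ contained in $\Ker\Delta$, and let $f\in D^p(G)$. Let $\nu_k$ be compactly supported probability measures on $M$ with densities at most $1/V_k$. Assume that
$$V_k\to\infty\qquad\text{and}\qquad\sup_{m\in\supp\nu_k}\|b(m)\|=o\big(V_k^{1/p}\big).$$
Then for every $n\in M$ and every compact set $\Omega\subseteq G$,
$$\lim_{k\to\infty}\int_\Omega\iint\big[f(xnm)-f(xm')\big]\,d\nu_k(m)\,d\nu_k(m')\,dx=0.$$
\end{cor}

\begin{proof}
The measure $\mu_k=\frac12(\nu_k+\delta_n*\nu_k)$ has density at most $1/V_k$. For $x\in G$, let $E_k(x)$ be the energy, with respect to $\mu_k$, of the function $y\mapsto f(xy)$ on $M$. By Lemma~\ref{lem:sub}(a) and the inequality $\|b(nm)\|\le\|b(n)\|+\|b(m)\|$,
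$$\int_\Omega E_k(x)\,dx\le c(\Omega)\int\|b(m)\|^p\,d\mu_k(m)=o(V_k).$$
By H\"older's inequality, $\int_\Omega(E_k(x)/V_k)^{1/p}dx$ tends to $0$.

Fix $0<\eps\le1/2$. When $E_k(x)$ is finite, let $c$ be the constant given by Theorem~\ref{thm:poincare}. The inner double integral in the statement is at most
$$2\int\big[f(xm)-c\big]\,d\mu_k(m)\le8\eps+2C_p\,\eps^{-2}\big(E_k(x)/V_k\big)^{1/p}.$$
Integrate over $\Omega$, let $k\to\infty$, and then let $\eps\to0$.
\end{proof}

\section{Vanishing for unimodular groups}\label{sec:unimod}

In this section we prove Theorem~\ref{thm:B}. Thus $G$ is unimodular and $M$ is a noncompact closed amenable normal subgroup, which is then unimodular too. By Lemma~\ref{lem:trunc}, it suffices to show that a Dirichlet function $f$ with $|f|\le1/2$ is negligible. We fix such a function.

Assume until \S\ref{sec:general} that $G$ is generated by a compact symmetric identity neighbourhood $S$, with word length $|\cdot|_S$. Then $\|b(g)\|\le C|g|_S$ for some constant $C$. The relative growth function
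$$V(r)=|M\cap S^r|\qquad(r\ge1)$$
is positive and tends to infinity. We distinguish two cases, according to whether the series
\begin{equation}\label{eq:series}
\sum_{k\ge0}2^k\,V(2^k)^{-1/p}
\end{equation}
converges or diverges.

\subsection{Fast growth}

In the first case we diffuse $f$ until it converges, in the spirit of Gournay's boundary values~\cite{Go2}. The Poincar\'e inequality shows that the limit is constant.

\begin{prop}\label{prop:fast}
If the series \eqref{eq:series} converges, then $f$ is negligible.
\end{prop}

\begin{proof}
Let $\mu_k$ be the uniform probability measure on $M\cap S^{2^k}$ and put $\nu_k=\mu_0*\dots*\mu_k$. Then $\nu_k$ is supported in $S^{2^{k+1}}$ and has density at most $1/V(2^k)$. Since the terms of \eqref{eq:series} tend to $0$, Corollary~\ref{cor:key} applies to $(\nu_k)$. As $|f|\le1/2$, it shows that the functions $f_k=\rho(\nu_k)f$ satisfy
\begin{equation}\label{eq:loc}
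\rho(n)f_k-f_k\longrightarrow0\quad\text{in }L^1_{\mathrm{loc}}(G),\quad\text{for each }n\in M.
\end{equation}
Moreover $f_{k+1}-f_k=\rho(\nu_k)w_k$, where $w_k=\int b\,d\mu_{k+1}$ has norm at most $C2^{k+1}$.

Let $\chi$ be a probability measure on $G$ with continuous density and compact support $\Omega$. By H\"older's inequality, there is a constant $C'$ such that
$$|(\rho(\chi)v)(x)|\le C'\,\|\one_{x\Omega}\,v\|\qquad(v\in L^p(G),\ x\in G).$$
In particular, $\rho(\chi)$ maps $L^p(G)$ into $C_0(G)$. The functions $u_k=\rho(\chi)f_k$ are continuous, and Lemma~\ref{lem:sub}(b) gives
$$\|u_{k+1}-u_k\|_\infty\le CC'c(\Omega)^{1/p}\,2^{k+1}V(2^k)^{-1/p}.$$
Hence $u_k$ converges uniformly to a continuous function $u$. As $f_k-f\in L^p(G)$ for all $k$, we have
\begin{equation}\label{eq:C0}
u-\rho(\chi)f\in C_0(G).
\end{equation}

We claim that $u$ is $\rho(M)$-invariant. For $n\in M$ and $D\subseteq G$ compact, writing $xng=xg\cdot g\inv ng$ gives
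$$\int_D|u_k(xn)-u_k(x)|\,dx\le\int\big\|\one_{Dg}\big(\rho(g\inv ng)f_k-f_k\big)\big\|_1\,d\chi(g).$$
The integrand on the right is bounded by $\vol(D)$, and it tends to $0$ for each $g$ by \eqref{eq:loc}. The claim follows by dominated convergence and the continuity of $u$.

Now let $g\in G$ and $h=\rho(g)u-u$. Since $M$ is normal, $h$ is $\rho(M)$-invariant. By \eqref{eq:C0} it belongs to $C_0(G)+L^p(G)$. So for each $t>0$, the indicator function of $\{|h|>t\}$ is a $\rho(M)$-invariant vector of $L^p(G)$, and is zero by Lemma~\ref{lem:sub}(c). Thus $h=0$ for all $g$, that is, $u$ is constant. By \eqref{eq:C0} and Lemma~\ref{lem:trunc}, the function $\rho(\chi)f$ is negligible, and hence so is $f$.
\end{proof}

\subsection{Slow growth}

In the second case we adapt Tessera's averaging argument~\cite{Tes}, using measures on $M$ which are almost invariant under conjugation by $G$.

\begin{prop}\label{prop:slow}
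If the series \eqref{eq:series} diverges, then $f$ is negligible.
\end{prop}

\begin{proof}
Divergence has two consequences. First, conjugation by $G$ preserves the Haar measure of $M$. Indeed, if some $g$ multiplied it by $\gamma>1$, then $V(2j|g|_S+1)\ge\gamma^jV(1)$ for all $j$, so $V$ would grow exponentially. Second, there are arbitrarily large integers $r$ with
$$V(4r)\le16^p\,V(r),$$
for otherwise $V(2^k)$ would be at least a positive multiple of $4^{pk}$.

For such an $r$, let $\tau(m)=\max(0,2r-|m|_S)$ and let $\nu$ be the probability measure on $M$ with density proportional to $\tau$. Since $\int_M\tau\ge rV(r)$, this density is at most $2/V(r)$. For $s\in S$, let $\nu^s$ be the image of $\nu$ under $m\mapsto sms\inv$; its density obeys the same bound. The functions $\tau(m)$ and $\tau(s\inv ms)$ vanish outside $S^{4r}$ and differ by at most $2$. Hence the total variation of $\nu^s-\nu$ is at most
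$$\frac{2V(4r)}{rV(r)}\le\frac{2\cdot16^p}{r}.$$
Since $\rho(s)\rho(\nu)=\rho(\nu^s)\rho(s)$, we have
$$b_{\rho(\nu)f}(s)=\rho(\nu^s)b(s)+\int b\,d(\nu^s-\nu).$$
As $r\to\infty$, both terms tend to $0$ uniformly in $s\in S$: the first by Lemma~\ref{lem:sub}(c), the second by Lemma~\ref{lem:sublin}. Every compact set lies in a power of $S$, so $\rho(\nu)f$ tends to $0$ in $D^p(G)$. As $f-\rho(\nu)f\in L^p(G)$, the function $f$ is negligible.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}\label{sec:general}

Propositions~\ref{prop:fast} and~\ref{prop:slow} prove the theorem when $G$ is compactly generated. In general, fix a compact set $Q$ and $\eta>0$. We must modify $f$ by an element of $L^p(G)$ so that its cocycle has norm at most $2\eta$ on $Q$. Write $G$ as an increasing union of compactly generated open subgroups $G_i$ containing $Q$.

Suppose first that some $M\cap G_i$ is noncompact. By tightness of $b(Q)$, there is a finite union $X$ of left cosets of $G_i$ with $\|\one_{G\setminus X}\,b(g)\|\le\eta$ for all $g\in Q$. For each $x\in G$, the function $y\mapsto f(xy)$ belongs to $D^p(G_i)$, and is negligible by the compactly generated case. We may therefore modify $f$ by an $L^p$ function on each coset in $X$ so that $\|\one_X\,b(g)\|\le\eta$ for all $g\in Q$. This does not affect $b(g)$ outside $X$.

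Otherwise, the groups $M\cap G_i$ are compact open subgroups of $M$ whose measures tend to infinity. Let $\nu_i$ be the Haar probability measure of $M\cap G_i$. It is invariant under conjugation by $G_i$, so $b_{\rho(\nu_i)f}(g)=\rho(\nu_i)b(g)$ for $g\in Q$. By Lemma~\ref{lem:sub}(c), this tends to $0$ uniformly on $Q$.\qed

\section{From cocycles to compacting automorphisms}\label{sec:nonunimod}

\subsection{Non-unimodular groups}

The other half of Theorem~\ref{thm:A} is contained in the following statement.

\begin{thm}\label{thm:nonunimod}
Let $G$ be a non-unimodular locally compact group with a noncompact closed amenable normal subgroup $R$, and assume that $\Hp(G)\neq0$. Then $\log\Delta\colon G\to\RR$ has closed image and noncompact kernel, and conjugation by any $\xi\in G$ with $\Delta(\xi)>1$ is compacting on $\Ker\Delta$.
\end{thm}

We keep these hypotheses in the lemmas below. Put $M=R\cap\Ker\Delta$. This is a closed normal subgroup of $G$, and it is amenable and unimodular.

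\begin{lem}\label{lem:noncompact}
The group $M$ is noncompact.
\end{lem}

\begin{proof}
We have $[G,R]\subseteq M$, so $R/M$ is central in $G/M$. If $M$ were compact, $\Delta$ would be the pull-back of the modular function of $G/M$, which is trivial on the centre. Then $R=M$ would be compact.
\end{proof}

Fix $\xi$ with $\Delta(\xi)>1$ and put $\lambda=\Delta(\xi)^{-1/p}<1$. We use a normalization due to Pansu~\cite{Pan} and Cornulier--Tessera~\cite[\S2.1]{CT}. Take $f\in D^p(G)$ outside $L^p(G)+\RR$. The series $\sum_{j\ge0}\rho(\xi)^jb(\xi)$ converges in $L^p(G)$, and adding its sum to $f$ produces a $\rho(\xi)$-invariant function. We may thus assume that $\rho(\xi)f=f$ and $b\neq0$. Then $b(\xi g\xi\inv)=\rho(\xi)b(g)$, so that
\begin{equation}\label{eq:scaling}
\|b(\xi g\xi\inv)\|=\lambda\|b(g)\|\qquad\text{for all }g\in G.
\end{equation}

\begin{lem}\label{lem:properM}
For every $r>0$, the set $A_r=\{m\in M:\|b(m)\|\le r\}$ is compact.
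\end{lem}

\begin{proof}
Suppose that every $A_r$ has infinite measure. For $k\ge1$, let $\nu_k$ be the uniform probability measure on a compact subset of $A_{1/k}$ of measure at least $k$. Let $n\in M$ and let $\Omega\subseteq G$ be compact. We integrate the inequality
$$\big[f(xn)-f(x)\big]\le\big[f(xnm)-f(xm')\big]+|b(m)(xn)|+|b(m')(x)|$$
over $x\in\Omega$, and over $m,m'$ with respect to $\nu_k$. The integral of the first term on the right tends to $0$ by Corollary~\ref{cor:key}. Each of the other two integrals is at most $\vol(\Omega)^{1-1/p}/k$. Hence $b(n)=0$, that is, $f$ is $\rho(M)$-invariant. Since $M$ is normal, every $b(g)$ is then $\rho(M)$-invariant. By Lemmas~\ref{lem:sub}(c) and~\ref{lem:noncompact} we get $b=0$, a contradiction.

So $A_{2r}$ has finite measure for some $r>0$. The set $A_r$ is closed and contains a compact identity neighbourhood $U$ of $M$, and $A_rU\subseteq A_{2r}$. A maximal family of disjoint translates $m_iU$ with $m_i\in A_r$ is therefore finite, and the sets $m_iUU\inv$ cover $A_r$. Thus $A_r$ is compact. By \eqref{eq:scaling}, so is $A_{r/\lambda^j}=\xi^{-j}A_r\xi^j$ for every $j$. The lemma follows.
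\end{proof}

Properness now spreads from $M$ to the rest of the group.

\begin{lem}\label{lem:properG}
For some $r>0$, the set
$$B_r=\{g\in G:\ |\log\Delta(g)|\le1\ \text{ and }\ \|b(g)\|\le r\}$$
is compact.
\end{lem}

\begin{proof}
By the two previous lemmas, some $m\in M$ satisfies $b(m)\neq0$. After rescaling $f$, we may assume that $v=b(m)$ has norm $1$. Put $r=1/12$. Since $b(A_4)$ is compact, there is a compact set $D\subseteq G$ with
$$\|\one_{G\setminus D}\,w\|<r/3\qquad\text{for all }w\in b(A_4).$$
This applies in particular to $w=v$.

Let $g\in B_r$ and $m'=gmg\inv\in M$. The operator $\rho(g)$ multiplies norms by a factor between $1/3$ and $3$. Applying the cocycle identity to $gm=m'g$, we find
$$\|\rho(g)v-b(m')\|=\|\rho(m')b(g)-b(g)\|\le2r.$$
Hence $m'\in A_4$, and so $\|\one_{G\setminus D}\,\rho(g)v\|\le3r$. It follows that
$$3\,\|\one_{Dg}\,v\|\ge\|\one_D\,\rho(g)v\|\ge1/3-3r=r.$$
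By the choice of $D$, the set $Dg$ must meet $D$. Thus the closed set $B_r$ is contained in $D\inv D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonunimod}]
The kernel of $\Delta$ is noncompact by Lemma~\ref{lem:noncompact}. Let $B_r$ be as in Lemma~\ref{lem:properG}. If $|\log\Delta(g)|\le1$, then \eqref{eq:scaling} shows that $\xi^jg\xi^{-j}\in B_r$ for all large $j$. Taking $g\in\Ker\Delta$, we see that $\xi$ is compacting on $\Ker\Delta$. We also see that
$$\log\Delta(G)\cap[-1,1]=\log\Delta(B_r),$$
which is compact. A subgroup of $\RR$ which meets $[-1,1]$ in a compact set is closed.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A} and its corollaries}

Besides \cite[Theorem~A]{CCMT}, we use the following known results.

\begin{enumerate}[(a)]
\item A $\sigma$-compact locally compact group is amenable and non-elementary hyperbolic if it has a continuous homomorphism to $\RR$ with closed image and noncompact kernel, such that conjugation by some element outside the kernel is compacting on the kernel \cite[Theorem~7.3]{CCMT}.

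\item If $\alpha$ is a compacting automorphism of a noncompact locally compact group $H$, then $\Hp(H\rtimes_\alpha\ZZ)\neq0$ for all large $p$. If $H$ is totally disconnected, then $H\rtimes_\alpha\ZZ$ is quasi-isometric to the $3$-regular tree. See Proposition~6, Theorem~7 and the paragraph following it in~\cite{CT}. (The contractions of~\cite{CT} are exactly the compacting automorphisms, by \cite[Proposition~6.1]{CCMT}.)

\item The non-vanishing of $\Hp$ is a quasi-isometry invariant of compactly generated locally compact groups and of connected graphs of bounded degree (Pansu; see \cite[Appendix~B]{CT}). For such a graph, it is equivalent to the existence of a non-constant $p$-harmonic function of finite $p$-energy (see~\cite{Tes}).

\item A non-amenable hyperbolic locally compact group with a closed cocompact amenable subgroup is a standard rank one group modulo a compact normal subgroup \cite[Theorem~D]{CCMT}.
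\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
(i)$\Rightarrow$(ii) By Theorem~\ref{thm:B}, the group $G$ is not unimodular. By Theorem~\ref{thm:nonunimod}, the homomorphism $\log\Delta$ satisfies the hypotheses of (a).

\medskip\noindent
(ii)$\Leftrightarrow$(iii) This is \cite[Theorem~A]{CCMT}.

\medskip\noindent
[(ii) and (iii)]$\Rightarrow$(i) The group $G$ is itself amenable and noncompact. It is quasi-isometric to its cocompact subgroup $H\rtimes_\alpha\ZZ$, so (b) and (c) apply.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
A closed cocompact amenable subgroup $P$ is quasi-isometric to $G$. If $P$ is compact, both conditions fail. Otherwise, they are equivalent for $P$ by Theorem~\ref{thm:A}, and hence for $G$ by (c). The last assertion follows from (d).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
We may assume that $X$ is infinite. The given group $G$ is then noncompact, compactly generated, totally disconnected and quasi-isometric to $X$. If $X$ carries a function as in the statement, then $\Hp(G)\neq0$ by (c). Since $G$ contains no copy of $\RR$, Theorem~\ref{thm:A} gives $G=H\rtimes_\alpha\ZZ$, and (b) applies. Conversely, if $X$ is quasi-isometric to the $3$-regular tree, then $G$ is non-elementary hyperbolic, and Theorem~\ref{thm:A} and (c) provide the function.
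\end{proof}

\section{An amenable group with a Morse element}\label{sec:morse}

We finally prove Theorem~\ref{thm:E}. As in~\cite{OOS}, the group $\Gamma$ is a limit of HNN extensions of finite groups. The new point is that the contraction constant of $\la t\ra$ in each of them depends only on the edge group, which is fixed one step before the vertex group is chosen.

\subsection{The approximating groups}

Put $K_{-1}=1$ and $K_0=\la a_0\ra=\ZZ/2\ZZ$. We construct finite groups $K_n=\la a_0,\dots,a_n\ra$ of strictly increasing orders, such that both $a_i\mapsto a_i$ and $a_i\mapsto a_{i+1}$ define embeddings $K_{n-1}\to K_n$. Given $K_n$, consider the HNN extension
$$\Gamma_n=\la K_n,t\mid ta_it\inv=a_{i+1}\text{ for }0\le i<n\ra,$$
with the word metric defined by $a=a_0$ and $t$. Let $P_n$ be the amalgamated product of two copies $\la a_0,\dots,a_n\ra$ and $\la a_1,\dots,a_{n+1}\ra$ of $K_n$ over $\la a_1,\dots,a_n\ra$. Then $\Gamma_n$ is also the HNN extension of $P_n$ in which $t$ conjugates the first factor to the second. We take for $K_{n+1}$ a finite quotient of $P_n$ into which the union of the two factors injects. This gives $|K_{n+1}|>|K_n|$ and an epimorphism $\Gamma_n\to\Gamma_{n+1}$.

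\begin{lem}\label{lem:inj}
The quotient $K_{n+1}$ can be chosen so that $\Gamma_n\to\Gamma_{n+1}$ is injective on any prescribed finite set $\Sigma$.
\end{lem}

\begin{proof}
Write each nontrivial element of $\Sigma\inv\Sigma$ as a reduced word in the HNN extension of $P_n$. The group $P_n$ is virtually free, hence residually finite. So it has a finite quotient which is injective on the set consisting of the two factors and of all the $P_n$-letters of these words. The words remain reduced and nontrivial in $\Gamma_{n+1}$, and Britton's lemma applies.
\end{proof}

The exponent sum of $t$ shows that $L=\la t\ra$ is a geodesic line in $\Gamma_n$. Put $D_n=2n|K_{n-1}|$. This bounds the word length of the elements of $\la a_0,\dots,a_{n-1}\ra$.

\begin{lem}\label{lem:contr}
Let $x,y\in\Gamma_n$ satisfy $d(x,y)\le d(x,L)$, and let $x',y'\in L$ be closest to $x,y$ respectively. Then $d(x',y')\le6D_n+2$.
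\end{lem}

\begin{proof}
The vertices $t^iK_n$ form a line in the Bass--Serre tree of $\Gamma_n$. For $z\in\Gamma_n$, let $h(z)$ be the index $i$ of the vertex of this line closest to $zK_n$. An edge of the Cayley graph lying over the edge from $t^{i-1}K_n$ to $t^iK_n$ has an endpoint in $t^i\la a_0,\dots,a_{n-1}\ra$. Consequently
\begin{equation}\label{eq:cut}
d(z,w)\ge d(z,t^i)+d(t^i,w)-2D_n\qquad\text{whenever }h(z)<i\le h(w).
\end{equation}
Applied to the pair $\{x,x'\}$, with $i=h(x)$ or $i=h(x)+1$, this gives $d(x',t^{h(x)})\le2D_n+1$. The same holds for $y$, which settles the case $h(x)=h(y)$.

If $h(x)\neq h(y)$, then \eqref{eq:cut} applies to the pair $\{x,y\}$ with $i=h(x)$ or $i=h(x)+1$. Since $d(x,t^i)\ge d(x,L)\ge d(x,y)$, it gives $d(t^i,y)\le2D_n$. Hence $d(t^i,y')\le4D_n$, while $d(t^i,x')\le2D_n+2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:E}}

Once $K_n$ has been chosen, $D_{n+1}$ is known. Pick a positive integer $R_n$, larger than the previous ones, with $\omega(R_n)\ge6D_{n+1}+2$. Then use Lemma~\ref{lem:inj} to choose $K_{n+1}$ so that $\Gamma_n\to\Gamma_{n+1}$ is injective on the ball of radius $8R_n$ about the identity.

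Let $\Gamma$ be the direct limit of the groups $\Gamma_n$. The exponent sum of $t$ maps $\Gamma$ onto $\ZZ$ and shows that $L$ is geodesic. Its kernel is generated by the elements $t^iat^{-i}$, any $n+1$ consecutive ones of which generate a copy of $K_n$. So the kernel is infinite and locally finite. The map $\Gamma_n\to\Gamma$ is injective on the ball of radius $8R_n$, and hence restricts to an isometry between the balls of radius $4R_n$.

Let $x,y,x',y'$ be as in the theorem, let $r=d(x,L)$, and let $n$ be minimal with $r\le R_n$. Translating by a power of $t$, we may assume that $x'=1$. Then $x$ and $y$ have length at most $2r$. Both in $\Gamma$ and in $\Gamma_n$, a point of $L$ closest to an element of length at most $2r$ has length at most $4r$. The whole configuration therefore lifts isometrically to $\Gamma_n$, with closest points lifting to closest points. Lemma~\ref{lem:contr} gives $d(x',y')\le6D_n+2$. If $n=0$, this bound is $2\le\omega(r)$. If $n>0$, it is at most $\omega(R_{n-1})\le\omega(r)$.\qed

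\begin{thebibliography}{CCMT15}

\bibitem[ACGH17]{ACGH}
G.~Arzhantseva, C.~Cashen, D.~Gruber and D.~Hume, \emph{Characterizations of Morse quasi-geodesics via superlinear divergence and sublinear contraction}, Doc. Math. \textbf{22} (2017), 1193--1224.

\bibitem[BMV05]{BMV}
M.~Bourdon, F.~Martin and A.~Valette, \emph{Vanishing and non-vanishing for the first $L^p$-cohomology of groups}, Comment. Math. Helv. \textbf{80} (2005), 377--389.

\bibitem[CCMT15]{CCMT}
P.-E.~Caprace, Y.~Cornulier, N.~Monod and R.~Tessera, \emph{Amenable hyperbolic groups}, J. Eur. Math. Soc. \textbf{17} (2015), 2903--2947; arXiv:1202.3585.

\bibitem[CG86]{CG}
J.~Cheeger and M.~Gromov, \emph{$L_2$-cohomology and group cohomology}, Topology \textbf{25} (1986), 189--215.

\bibitem[CT11]{CT}
Y.~Cornulier and R.~Tessera, \emph{Contracting automorphisms and $L^p$-cohomology in degree one}, Ark. Mat. \textbf{49} (2011), 295--324; arXiv:0908.2603.

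\bibitem[DMS10]{DMS}
C.~Dru\c{t}u, S.~Mozes and M.~Sapir, \emph{Divergence in lattices in semisimple Lie groups and graphs of groups}, Trans. Amer. Math. Soc. \textbf{362} (2010), 2451--2505.

\bibitem[GL23]{GL}
A.~Gournay and C.~Le~Coz, \emph{Separation profile, isoperimetry, growth and compression}, Ann. Inst. Fourier \textbf{73} (2023).

\bibitem[Gou14]{Go1}
A.~Gournay, \emph{Vanishing of $\ell^p$-cohomology and transportation cost}, Bull. Lond. Math. Soc. \textbf{46} (2014); arXiv:1207.0451.

\bibitem[Gou15]{Go2}
A.~Gournay, \emph{Boundary values, random walks and $\ell^p$-cohomology in degree one}, Groups Geom. Dyn. \textbf{9} (2015); arXiv:1303.4091.

\bibitem[Gou25]{Go3}
A.~Gournay, \emph{Radial isoperimetry and absence of harmonic functions with $\ell^p$-gradient}, arXiv:2509.22731.

\bibitem[Gre69]{Gre}
F.~P.~Greenleaf, \emph{Invariant means on topological groups and their applications}, Van Nostrand, 1969.

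\bibitem[Gro93]{Gro}
M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. \textbf{182}, Cambridge Univ. Press, 1993.

\bibitem[Hei74]{Hei}
E.~Heintze, \emph{On homogeneous manifolds of negative curvature}, Math. Ann. \textbf{211} (1974), 23--34.

\bibitem[KS94]{KS}
J.~Koml\'os and E.~Szemer\'edi, \emph{Topological cliques in graphs}, Combin. Probab. Comput. \textbf{3} (1994), 247--256.

\bibitem[LB17]{LB}
A.~Le~Boudec, \emph{Locally compact lacunary hyperbolic groups}, Groups Geom. Dyn. \textbf{11} (2017); arXiv:1409.8041.

\bibitem[Maz85]{Maz}
V.~G.~Maz'ya, \emph{Sobolev spaces}, Springer, 1985.

\bibitem[OOS09]{OOS}
A.~Yu.~Olshanskii, D.~V.~Osin and M.~V.~Sapir, \emph{Lacunary hyperbolic groups}, with an appendix by M.~Kapovich and B.~Kleiner, Geom. Topol. \textbf{13} (2009), 2051--2140.

\bibitem[Pan07]{Pan}
P.~Pansu, \emph{Cohomologie $L^p$ en degr\'e 1 des espaces homog\`enes}, Potential Anal. \textbf{27} (2007), 151--165.

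\bibitem[Tes09]{Tes}
R.~Tessera, \emph{Vanishing of the first reduced cohomology with values in an $L^p$-representation}, Ann. Inst. Fourier \textbf{59} (2009), 851--876; arXiv:math/0611001.

\bibitem[Tho26]{Tho}
A.~Thom, \emph{Sublinear growth of 1-cocycles and uniform convexity}, arXiv:2603.22049.

\end{thebibliography}

\end{document}
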